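\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\step}[1]{\par\smallskip\noindent$\blacktriangleright$ \textbf{#1 :}}
\title{Nonlinear asymptotic stability of BGK waves: smooth electron-states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the one dimensional periodic Vlasov-Poisson equation has spatially inhomogeneous traveling waves (BGK waves) which are nonlinearly asymptotically stable. They bifurcate, with the speed as parameter, from any compactly supported homogeneous equilibrium of Gevrey index $\sigma<2$ whose only non-decaying mode is a first harmonic traveling outside the velocity range. More generally, every small Gevrey perturbation of such an equilibrium, supported on the same side of the wave speed, relaxes to a BGK wave. The electric field converges at a stretched exponential rate and the distribution function scatters along the flow of the limiting wave. No symmetry is imposed, and the final amplitude is computed to first order. The bifurcation argument is applied to the solution itself in order to select the limit.
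\end{abstract}
\tableofcontents

\section{Introduction}
We first describe the model and the waves under consideration. We then write the dynamics in coordinates adapted to a wave, and state our results.

\subsection{The Vlasov-Poisson equation and smooth electron-states}
On $\T=\mathbb R/2\pi\mathbb Z$, electrons in a uniform neutralizing background obey
\begin{equation}\label{VP}
\p_tf+v\p_xf+E\p_vf=0,\qquad E=-\p_x\Phi,\qquad-\p_{xx}\Phi=P\int_{\mathbb R}f\,dv .
\end{equation}
Here $P$ removes the mean in $x$, and $\Phi$ has zero mean. Smooth compactly supported data generate unique global smooth solutions, see \cite{CR84}. By Gronwall's lemma these depend smoothly on the data over bounded time intervals. Throughout, $\|\cdot\|$ is the supremum norm.

The traveling waves of \eqref{VP} with non-zero field are named after Bernstein, Greene and Kruskal \cite{BGK}. Roulley \cite{R23} constructed, by bifurcation from flat strips, traveling patches bounded by two graphs whose speed lies outside the strip. He called them electron-states; see \cite{FR26,R26} for extensions. We study their smooth counterparts, which carry a continuum of such graphs.

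\begin{defin}\textbf{(Smooth electron-states)}
A smooth electron-state $(f_*,\varphi,c)$ is a solution $f=f_*(x-ct,v)$, $\Phi=\varphi(x-ct)$ of \eqref{VP} with
$$f_*(x,v)=\mathbf 1_{v>c}\,\mathfrak m\big(\tfrac12(v-c)^2+\varphi(x)\big),\qquad\mathfrak m\in C_c^\infty\big((\max\varphi,\infty)\big).$$
It is a BGK wave when $\varphi\neq0$.
\end{defin}

\subsection{Perturbative approach in layer coordinates}
Fix $0<a<b$, and set $I=[\frac a2,2b]$ and $\cD_j=\{u\in\mathbb C:\operatorname{dist}(u,I)<ja/20\}$. Let $c\in\mathbb R$ and let $\varphi$ be real on $\T$, of zero mean and holomorphic in $|\operatorname{Im}x|<1$. Assume that
$$\varepsilon\triangleq|c|+\sup_{|\operatorname{Im}x|<1}|\varphi|$$
is small. We work in the frame of speed $c$, still denoting the position by $x$. We label the energy curves $v=c+V(x,u)$ by their mean relative velocity $u$:
$$V(x,u)\triangleq\sqrt{2\big(H(u)-\varphi(x)\big)},\qquad\theta(x,u)\triangleq u\int_0^x\frac{dx'}{V(x',u)}=x+\vartheta(x,u).$$
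The energy $H(u)$ is determined by requiring $\vartheta$ to be periodic. By the inverse function theorem, these functions are holomorphic in $u\in\cD_4$, where
\begin{equation}\label{close}
V-u,\quad H'-u,\quad\vartheta\quad\text{are }O(\varepsilon).
\end{equation}
Write the electric field in this frame as $-\varphi'(x)+F(t,x)$. Since $dv=H'du/V$, equation \eqref{VP} and the conservation of charge become, for $f$ supported in $u\in I$,
\begin{equation}\label{VPu}
\p_tf+V\p_xf+\frac{FV}{H'}\p_uf=0,\qquad\p_tF=-P\int fH'\,du .
\end{equation}
The average of a function along the curves is
$$\langle q\rangle(u)\triangleq\frac u{2\pi}\int_\T\frac{q(x,u)}{V(x,u)}dx .$$

\subsection{Main results}
Nonlinear Landau damping near Penrose stable homogeneous equilibria is known since Mouhot and Villani \cite{MV}, see also \cite{BMM,GNR}. When damping fails, BGK waves are the classical candidates for the final state \cite{HD,LZ}. Nonlinear instability results for these waves are in \cite{GS,Lin}. On the side of stability, the results we know are linear. Guo and Lin \cite{GL} constructed spectrally stable small waves that are flat near the wave speed, and left open the problem of Landau damping near their uneven waves. Linear damping results are in \cite{De,HM,We}, and Bian, Grenier, Huang and Pausader \cite{BGHP} determined the linear stability of generic small waves. For related inhomogeneous models, nonlinear phase mixing was obtained on long but finite time intervals by Chaturvedi and Luk \cite{CL} and by Faou, Rousset and Seetohul \cite{FRS}. We prove nonlinear asymptotic stability of BGK waves for all times, which to our knowledge was not known for any such wave.

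Let $1<\sigma<2$ and, for $R_0\geqslant1$,
$$\|h\|_{\sigma,R_0}\triangleq\sup_\alpha\frac{\|\p^\alpha_{x,v}h\|}{R_0^{|\alpha|}\,|\alpha|!^{\sigma}}\cdot$$
Let $\mu(v)\geqslant0$ be of Gevrey class $\sigma$ with compact support in $(a,b)$. Its Penrose function
$$\cP(c)\triangleq\int\frac{\mu'(v)}{v-c}dv,\qquad\operatorname{Im}c>0,$$
extends continuously to $\operatorname{Im}c\geqslant0$. We assume that there is a single non-decaying mode:
\begin{equation}\label{S}
\text{for }k\in\mathbb N^*\text{ and }\operatorname{Im}c\geqslant0,\qquad\cP(c)=k^2\iff(k,c)=(1,0).\tag{S}
\end{equation}
The speed of this mode has been normalized to $0$ by Galilean invariance. Lemma \ref{examples} provides many examples, among them translates of suitable multiples of $\exp\big(-v-v^{-2}(1-v)^{-2}\big)\mathbf 1_{(0,1)}$.

\begin{theo}\label{thm1}\textbf{(Relaxation to a smooth electron-state)}
Assume \eqref{S}, and let $R_0\geqslant1$ and $0<\eta<1/\sigma$. There exist $\delta_0,C,C_k>0$ with the following property. Let $f$ solve \eqref{VP} with datum $f_{\rm in}$ supported in $\T\times[a,b]$ and $\|f_{\rm in}-\mu\|_{\sigma,R_0}\leqslant\delta\leqslant\delta_0$. Then there is a smooth electron-state $(f_\infty,\varphi,c)$, with $|c|+\|\varphi\|_{C^2}\leqslant C\delta$, such that the following holds.
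\begin{enumerate}[label=(\roman*)]
\item For all $t\geqslant0$, one has $\|E(t)+\varphi'(\cdot-ct)\|\leqslant C\delta e^{-t^\eta}$.
\item Let $\mathbf X_t$ be the flow of $\dot x=v-c$, $\dot v=-\varphi'(x)$. There is a smooth $f_+$ such that, for all $k$,
$$\big\|f(t,\cdot+ct,\cdot)\circ\mathbf X_t-f_+\big\|_{C^k}\leqslant C_k\delta e^{-t^\eta}.$$
Moreover $f(t,\cdot+ct,\cdot)\rightharpoonup f_\infty$ weakly in $L^2$ as $t\to\infty$.
\item If $f_{\rm in}=\mu+\delta h$ with $h$ fixed and $\delta\to0$, the first Fourier coefficients in $x$ satisfy
$$|\widehat\varphi(1)|=\frac{\delta}{\cP'(0)}\Big|\int\frac{\widehat h(1,v)}{v}dv\Big|+o(\delta).$$
In particular the limit is a BGK wave for small $\delta$ whenever this integral is non-zero.
\end{enumerate}
\end{theo}

\begin{theo}\label{thm2}\textbf{(Asymptotic stability of BGK waves)}
Assume \eqref{S} and let $R_0$ be large enough. There is a curve of non-negative smooth electron-states $(f_\lambda,\varphi_\lambda,c_\lambda)$, $0<\lambda<\lambda_0$, bifurcating from $\mu$, with $\varphi_\lambda=\lambda\cos x+O(\lambda^2)$ and with the following property. For each $\lambda$ and each $\epsilon>0$ there is $d>0$ such that, if $f_{\rm in}$ is supported in $\T\times[a,b]$ and $\|f_{\rm in}-f_\lambda\|_{\sigma,R_0}\leqslant d$, then the solution converges to a BGK wave $(f_\infty,\varphi,c)$ as in Theorem \ref{thm1}-(i)-(ii), and
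$$|c-c_\lambda|+\|\varphi-\varphi_\lambda\|_{C^1}+\sup_{t\geqslant0}\|f(t,\cdot+ct,\cdot)-f_\lambda\|\leqslant\epsilon .$$
\end{theo}

\begin{remark}
Let us comment on the scope of the results and on the proof.
\begin{enumerate}
\item The waves are small, the perturbations have the same period as the wave, and no particle is trapped. Trapped particles and the range $\sigma\geqslant2$ are not treated.
\item From \cite{R23} we take the description by graphs and the bifurcation in the speed from a simple eigenvalue outside the strip. The bifurcation is performed with $f(T)$ as an $L^1$ parameter, so it is insensitive to filamentation.
\item Near an inhomogeneous state the spatial Fourier modes are coupled, which obstructs the usual analysis of echoes, see \cite{FRS}. We measure instead the Gevrey regularity of $F$ \emph{in time}. As all particles pass the wave with non-zero speed, this regularity can be converted into decay.
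\item Several tools come from elsewhere. Decreasing Gevrey radii and the Volterra equation are used in \cite{MV,BMM,GNR}. Action-angle variables depending on the solution appear in \cite{CL,FRS}, and \cite{CL} exploits the decay of the time derivative of the potential. Freezing the modulation parameters at the final time is familiar from soliton theory \cite{BP}. Subsection \ref{low} is an optimally truncated averaging in the spirit of \cite{Ne}.
\end{enumerate}
\end{remark}

\section{Local construction}
In this section we attach a smooth electron-state to every distribution close to $\mu$, and study the linearized problem at low frequency.

\subsection{Velocity bifurcation}
Let $X$ be the Banach space of even, real, zero mean functions on $\T$ with a bounded holomorphic extension to $|\operatorname{Im}x|<1$. Let $I'=[\frac{3a}4,\frac{3b}2]$ and $f\in L^1(\T\times I')$. In the coordinates defined by $(\varphi,c)$, the density of $\langle f\rangle$ is
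$$\rho(x)=\frac1{2\pi}\iint f(x',v')\frac{u'}{V(x,u')}dx'dv',\qquad u'\triangleq u(x',v').$$
For smooth $f$, the triple $(\langle f\rangle,\varphi,c)$ is therefore a smooth electron-state if and only if
$$\Psi(\varphi,c,f)\triangleq\varphi+\p_{xx}^{-1}P\rho=0 .$$
The map $\Psi$ is real-analytic near $(0,0,\mu)$, from $X\times\mathbb R\times L^1$ to $X$, and $\Psi(0,c,f)=0$. Since $u/V=1+\varphi/u^2+O(\|\varphi\|_X^2)$,
$$d_\varphi\Psi(0,c,f)=\mathrm{Id}+\cP_f(c)\,\p_{xx}^{-1},\qquad\cP_f(c)\triangleq\frac1{2\pi}\iint\frac{f}{(v-c)^2}dxdv .$$
\step{Kernel and range} At $(c,f)=(0,\mu)$ this is the multiplier $1-k^{-2}$. Its kernel is spanned by $\cos x$. It is invertible on the subspace $X'$ of functions without first harmonic, because $(k^2-1)^{-1}$ is summable.
\step{Transversality} We have $\cP'(0)=2\int\mu v^{-3}dv>0$.

\smallskip
Following Crandall and Rabinowitz \cite{CR}, we apply the implicit function theorem to $\lambda^{-1}\Psi(\lambda(\cos x+z),c,f)$, with unknowns $(z,c)\in X'\times\mathbb R$ and parameters $(\lambda,f)$. This gives analytic solutions $\varphi(\lambda,f)=\lambda(\cos x+z(\lambda,f))$ and $c(\lambda,f)$ with
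\begin{equation}\label{branch}
\|z\|_X+|c|\leqslant C\big(|\lambda|+\|f-\mu\|_{L^1}\big),\qquad\cP_f\big(c(0,f)\big)=1 .
\end{equation}

Let $\mathcal U$ be the set of smooth $f$ supported in $\T\times I'$ and lying in a small $L^1$ ball around $\mu$. For $f\in\mathcal U$, write the first harmonic of its potential as $\lambda\cos(x-x_0)$ with $\lambda\geqslant0$. The \emph{wave attached to} $f$ is obtained by applying the construction to $(\lambda,f(\cdot+x_0,\cdot))$ and translating back. Thus $\varphi$ is even about $x_0$ and has the same first harmonic as the potential of $f$, and the profile of the wave is $\mu_*\triangleq\langle f\rangle$. The pair $(\varphi,c)\in C^1(\T)\times\mathbb R$ depends continuously on $f\in L^1$. This includes the case $\lambda=0$, since $\cP_f$ is translation invariant.

\subsection{The linearized operator at low frequency}
For $q(x,u)$ supported in $u\in I$ and $j=1,2,3$, define the weak norms
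$$[q]_j\triangleq\sup\Big\{\Big|\int q(x,u)\psi(u)du\Big|\ :\ x\in\T,\ \psi\text{ holomorphic on }\cD_j,\ |\psi|\leqslant1\Big\}.$$
Let $\cJ q$ be the solution of $V\p_x\cJ q=q-\langle q\rangle$ with $\langle\cJ q\rangle=0$. Let $\cA q\triangleq\p_x^{-1}P\int qH'V^{-1}du$ be the field generated by $q$. These operators are built from integrations and holomorphic multipliers. Together with Cauchy's inequality this gives
\begin{equation}\label{weak}
[\cJ q]_j+[\langle q\rangle]_j+\|\cA q\|\leqslant C[q]_j,\qquad[q]_{j+1}+[\p_uq]_{j+1}\leqslant C[q]_j .
\end{equation}
For the wave attached to $f\in\mathcal U$ we define, on continuous functions $F(x)$ of zero mean,
$$\cL(z)F=\sum_{j\geqslant0}z^j\cL_jF\triangleq F-\sum_{j\geqslant0}z^j\cA(-\cJ)^{j+1}\Big(\frac{FV\mu_*'}{H'}\Big).$$
Since $[\mu_*']_1\leqslant C\|\mu_*\|_{L^1}$, we have $\|\cL_j\|\leqslant C^{j+1}$.

\begin{lem}\label{pole}
If $\mathcal U$ is small enough, the following holds uniformly on $\mathcal U$.
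\begin{enumerate}[label=(\roman*)]
\item There are operators $\Pi_i$ with $\|\Pi_i\|\leqslant C^{i+1}$ and $\big(\sum_{i\geqslant0}z^i\Pi_i\big)\cL(z)=z^2\,\mathrm{Id}$.
\item If $\widehat{F_0}(\pm1)=0$, then $\|F_0\|+\|F_1\|\leqslant C\big(\|\cL_0F_0+\cL_1F_1\|+\|\cL_0F_1\|\big)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $f=\mu$, the operator $\cL(z)$ is the Fourier multiplier
$$\Delta_k(z)\triangleq1+\int\frac{\mu(v)\,dv}{(z+ikv)^2},\qquad\Delta_k(0)=1-k^{-2},\qquad\Delta_{\pm1}'(0)=\mp i\cP'(0)\neq0 .$$
Fix a small closed disc around $0$ on which $\Delta_{\pm1}$ vanish only at $0$ and $\Delta_k^{-1}-1=O(k^{-2})$ for $|k|\geqslant2$. By \eqref{close}, $\cL(z)$ differs from this multiplier by $O(\varepsilon+\|\mu_*-\mu\|_{L^1})$ on the disc.

\textbf{(i)} The block of $\cL(z)$ on the modes $|k|\geqslant2$ is invertible. Let $\mathfrak d(z)$ be the determinant of its $2\times2$ Schur complement. By Rouch\'e's theorem, $\mathfrak d$ has exactly two zeros in the disc. The reflection about $x_0$ anticommutes with $\cJ$ and $\cA$, hence conjugates $\cL(z)$ to $\cL(-z)$. So $\mathfrak d$ is even.

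We claim that $\mathfrak d(0)=0$. If $\varphi=0$, this is the identity in \eqref{branch}. Otherwise, note that $\cJ(\varphi''V\mu_*'/H')=\varphi'\mu_*'/H'$ is the $x$-derivative of the wave at fixed $v$. Its field is $-\varphi''$, so $\cL_0\varphi''=0$, which proves the claim.

Both zeros are thus at the origin, and $z^2\cL(z)^{-1}$ is holomorphic in the disc. It is uniformly bounded on the boundary, and Cauchy's inequality concludes.

\textbf{(ii)} Let $f=\mu$. The modes $\pm1$ of $\cL_0F_0+\cL_1F_1$ control those of $F_1$, and $\cL_0F_1$ controls the rest of $F_1$. Then $\cL_0F_0$ controls $F_0$. The inequality persists under small perturbations of $\cL_0$ and $\cL_1$.
\end{proof}

\section{Large time dynamics}
This section contains the nonlinear estimates. It is convenient to take $t=1$ as the initial time.

\subsection{The bootstrap}
Fix $\kappa\in(0,1)$ such that $\beta\triangleq1-\kappa$ satisfies $\sigma<1+\beta$ and $\eta<\beta/\sigma$. For $R$ large and $0<\omega\leqslant\frac1{100}$, set
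$$M_n\triangleq R^nn^{\sigma n},\qquad\ell(t)\triangleq\Big(\frac{\omega t^\beta}R\Big)^{1/\sigma},\qquad B_n(t)\triangleq M_nt^{-\beta n}=\Big(\omega\big(n/\ell(t)\big)^\sigma\Big)^n,$$
with $M_0=1$, and
$$W_n(t)\triangleq\begin{cases}t^{-3}B_n(t)&\text{if }n\geqslant\ell(t),\\ t^{-3}\omega^{\ell(t)}&\text{if }n\leqslant\ell(t).\end{cases}$$
Since $B_n(t)$ decreases in $n\in[0,\ell(t)]$, we always have $W_n\leqslant t^{-3}B_n$.

If $f(T)\in\mathcal U$, consider the traveling wave which at time $T$ is the wave attached to $f(T)$. We use its frame and its coordinates on the whole interval $[1,T]$, so that $F(t,x)=E(t,x+ct)+\varphi'(x)$. With $h\triangleq f-\mu_*(u)$, we have by construction
\begin{equation}\label{final}
F=\cA h,\qquad\langle h(T)\rangle=0,\qquad\widehat F(T,\pm1)=0 .
\end{equation}

\begin{prop}\label{boot}
There exist $R,\omega,K,\delta_0$ such that the following holds for $\delta\leqslant\delta_0$ and $\delta_1\triangleq K\delta$. Let $1\leqslant T\leqslant T_1$ and let $N_1$ be large enough in terms of $T_1$. If $f(T)\in\mathcal U$ and
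\begin{equation}\label{BA}
\|\p_t^nF(t)\|\leqslant\delta_1W_n(t)\qquad\text{for }1\leqslant t\leqslant T,\quad0\leqslant n\leqslant N_1,
\end{equation}
then \eqref{BA} holds with $\delta_1/2$ in place of $\delta_1$.
\end{prop}

The proof occupies Subsections \ref{dist}--\ref{mid}, where \eqref{BA} is assumed. It involves further parameters, and the order of choice is
$$R,\quad\omega,\quad\Lambda,\quad J,\quad\omega_0,\quad T_0,\quad K,\quad\delta_0 .$$
Constants $C$ depend only on $\mu,a,b,\sigma,\kappa,R_0$, and on $R$ once it is fixed. The finitely many conditions of the form $R\geqslant C$ involve constants independent of $R$. Constants $C_*$ and $C_k$ may also depend on $\omega,\Lambda,J$ (and on $k$). No constant depends on $T,T_1,N_1$. We freely increase $T_0$ and decrease $\delta_0$.

\subsection{Estimates on the distribution function}\label{dist}
At $t=1$, \eqref{BA} gives $\|\varphi'\|\leqslant C\delta_1$, hence $\lambda\leqslant C\delta_1$. Along characteristics, the derivative of $\frac12(v-c)^2+\varphi$ is $(v-c)F$. Velocities in $I'$ therefore vary by $O(\delta_1)$ on $[1,T]$. Consequently the velocity support of $f(t)$ stays within $C\delta_1$ of $[a,b]$, and by \eqref{branch}
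\begin{equation}\label{small}
\|f(t)-\mu\|+\|\mu_*-\mu\|+\varepsilon\leqslant C\delta_1 .
\end{equation}

We now replace $u$ by the phase
$$y\triangleq\theta(x,u)-ut,\qquad u=U(t,x,y),\qquad D\triangleq\p_t\big|_{x,y}.$$
Here $x,y\in\mathbb R$, and the symbol $\p_t$ keeps its meaning at fixed $(x,u)$. The function $U$ is the fixed point of $u\mapsto(x-y+\vartheta(x,u))/t$. Hence, if $t\geqslant1$ and $U(t,x,y)\in I$, then $U$ extends holomorphically, with values in $\cD_1$, to the polydisc of radius $rt$ around $(t,y)$, for a small fixed $r$.

Let $g\triangleq f-\mu(u)$ and $p\triangleq1/V$. The vector field $L\triangleq\p_x+p\p_t$ annihilates $u$ and $y$. In the variables $(t,x,y)$, equation \eqref{VPu} thus reads
\begin{equation}\label{geq}
Lg=\p_xg+pDg=F(w\p_yg-\nu),\qquad w\triangleq\frac{t-\vartheta_u}{H'},\qquad\nu\triangleq\frac{\mu'}{H'}\cdot
\end{equation}
From $DU=-u/(t-\vartheta_u)$ and \eqref{close} we get
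\begin{equation}\label{Dp}
Dp/p=\big(1+O(\varepsilon)\big)/t .
\end{equation}

\begin{lem}\label{lemg}
For $n\leqslant N_1$ and $1\leqslant t\leqslant T$, we have $\|D^ng(t)\|+[\p_t^ng(t)]_1\leqslant C\delta_1B_n(t)$.
\end{lem}
\begin{proof}
For $\alpha=(n,m)$ and $N=n+m$, put $\p^\alpha=D^n\p_y^m$ and $X_\alpha=A^mM_Nt^{\kappa N-n}$, with $A$ large. Let $\Xi$ be the supremum of $|\p^\alpha g|/X_\alpha$ over $N\leqslant N_1$ and $t\leqslant T$. It is finite since $g$ is smooth with compact support in $u$.

At $t=1$, write $g=(f-\mu(v))+(\mu(c+V)-\mu(u))$. Lemmas \ref{comp} and \ref{jets} and \eqref{small} give $|\p^\alpha g(1)|\leqslant C\delta_1X_\alpha(1)$ for $R$ large. The case $N=0$ follows from \eqref{small}. For $N\geqslant1$,
\begin{align*}
(L-Fw\p_y+nDp)\p^\alpha g={}&-m\,\p_yp\,D^{n+1}\p_y^{m-1}g-\sum_{|\gamma|\geqslant2}\binom\alpha\gamma\p^\gamma p\,D\p^{\alpha-\gamma}g\\
&+\sum_{\gamma\neq0}\binom\alpha\gamma\p^\gamma(Fw)\,\p_y\p^{\alpha-\gamma}g-\p^\alpha(F\nu).
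\end{align*}
Cauchy's inequality gives $|\p^\gamma p|\leqslant C(C/t)^{|\gamma|}|\gamma|!$. By \eqref{BA} and Lemmas \ref{comb} and \ref{comp},
$$|\p^\gamma(Fw)|\leqslant C\delta_1t^{-2}X_\gamma,\qquad|\p^\gamma(F\nu)|\leqslant C\delta_1t^{-3}X_\gamma .$$
Recall that $\sum_{|\gamma|=j}\binom\alpha\gamma=\binom Nj$ and $M_{N-i}\leqslant(RN)^{-i}M_N$. Using Lemma \ref{comb} again, the four terms on the right, divided by $X_\alpha$, are bounded respectively by
$$\frac{CN}{At}\Xi,\qquad\frac{CN}t\sum_{j\geqslant2}\Big(\frac CR\Big)^{j-1}\Xi,\qquad CAR\delta_1Nt^{\kappa-2}\,\Xi,\qquad C\delta_1t^{-3},$$
with $C$ independent of $A$ and $R$. By \eqref{Dp}, along the characteristics parametrized by $t$, the quotient $\p^\alpha g/X_\alpha$ is damped at the rate
$$n\frac{Dp}p+\frac{\kappa N-n}t\geqslant\frac{\kappa N}{2t}\cdot$$
Hence $\Xi\leqslant C\delta_1+C(A^{-1}+R^{-1}+AR\delta_1)\Xi$. Taking $A,R$ large and then $\delta_1$ small, we obtain $\Xi\leqslant C\delta_1$. The case $m=0$ is the first bound.

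For the second one, write $\int g\psi\,du=\int g\,\psi(U)(t-\vartheta_u)^{-1}dy$, an integral over a range of length $O(t)$. By Cauchy's inequality, its $n$-th time derivative is at most
$$C\delta_1\sum_{j\leqslant n}\frac{n!}{j!}\Big(\frac Ct\Big)^{n-j}B_j\leqslant C\delta_1B_n\sum_{i\geqslant0}\Big(\frac CR\Big)^i.\qedhere$$
\end{proof}

Let $\Gamma(t,y,u)$ denote $f$ in the variables $(t,y,u)$. It is $2\pi$-periodic in $y$, and the mean in $y$ of $\Gamma_T\triangleq\Gamma(T)$ is $\mu_*$.

\begin{lem}\label{scat}
If $3k+1\leqslant N_1$, then $\|\Gamma_T-\mu\|_{C^k}\leqslant C_k\delta_1$. Moreover, the derivatives of $\Gamma-\Gamma_T$ of order at most $k$ in $(t,y,u)$ are bounded at time $t\leqslant T$ by $C_k\delta_1\omega^{\ell(t)/3}$.
\end{lem}
\begin{proof}
We use the bound on $\Xi$, equation \eqref{geq}, and $\p_xF=P\int(g+\mu-\mu_*)H'V^{-1}du$. By induction on the number of $x$-derivatives, all derivatives of $g$ and $F$ of order at most $3k+1$ are bounded by $C_k\delta_1t^{C_k}$. Interpolating in $x$ with \eqref{BA}, those of $F$ of order at most $k$ are bounded by $C_k\delta_1t^{C_k}\omega^{\ell(t)/2}$. The time derivative of $\Gamma$ at fixed $(y,u)$ equals $-F\p_vf$, so it obeys the same bound. It remains to integrate in time.
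\end{proof}

\subsection{Derivatives of low order, and bounded times}\label{low}
\begin{lem}\label{lemlow}
If $\omega$ is small, then $\|\p_t^nF(t)\|\leqslant\frac14\delta_1W_n(t)$ for $T_0\leqslant t\leqslant T$ and $n\leqslant\ell(t)$.
\end{lem}
\begin{proof}
Write $\ell=\ell(t)$ and $m=\lceil2\ell\rceil\leqslant3\ell$. For $j=1,2$, let $O_j$ denote any quantity bounded by $\delta_1(C\omega^j)^{\ell}$, with $C$ \emph{independent of} $\omega$. Such bounds survive multiplication by $C^m$ or by $t$. They also survive integration over $[t,T]$, if $\omega$ is small and $T_0$ is large.

For $i\leqslant3m$ we have $B_i\leqslant(100\omega)^i\leqslant1$. So \eqref{BA} and Lemma \ref{lemg} yield
\begin{equation}\label{start}
\|\p_t^iF\|=O_1,\quad[\p_t^if]_1\leqslant C\quad(i\leqslant3m),\qquad\|\p_t^iF\|+[\p_t^ih]_1=O_2\quad(m\leqslant i\leqslant3m).
\end{equation}
With $Q\triangleq FV\p_uf/H'$, equation \eqref{VPu} gives $h=\langle h\rangle-\cJ(\p_th+Q)$. Iterating, and using \eqref{final},
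\begin{equation}\label{iter}
h=\langle h\rangle+(-\cJ)^m\p_t^mh+\sum_{j<m}(-\cJ)^{j+1}\p_t^jQ,\qquad\langle h\rangle(t)=\int_t^T\langle Q\rangle .
\end{equation}
By \eqref{weak} and \eqref{start}, $[\p_t^iQ]_2=O_1$ for $i\leqslant3m$. Differentiating \eqref{iter} with $m$ frozen, we get $[\p_t^ih]_2=O_1$ for $i\leqslant2m$.

Now split $Q=FV\mu_*'/H'+\widetilde Q$, where $\widetilde Q=FV\p_uh/H'$. The previous bound gives $[\p_t^i\widetilde Q]_3=O_2$ for $i\leqslant2m$. Also $\langle Q\rangle=\langle\widetilde Q\rangle$, because $F$ has zero mean. We apply $\cA\p_t^i$ to \eqref{iter}, and use \eqref{start} for the derivatives of order at least $m$. This gives
\begin{equation}\label{red}
\sum_{j=0}^{m-i}\cL_j\p_t^{i+j}F=O_2,\qquad0\leqslant i\leqslant m .
\end{equation}
By Lemma \ref{pole}-(i), for $0\leqslant k\leqslant m-2$,
$$\p_t^{k+2}F=\sum_{i=0}^{m-k}\Pi_i\sum_{j=0}^{m-k-i}\cL_j\p_t^{k+i+j}F=O_2 .$$
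The cases $i=0,1$ of \eqref{red} now read $\cL_0F+\cL_1\p_tF=O_2$ and $\cL_0\p_tF=O_2$. By \eqref{final} and Lemma \ref{pole}-(ii), $F$ and $\p_tF$ are $O_2$ at time $T$. Integrating $\p_t^2F$ twice backwards, they are $O_2$ on $[T_0,T]$.

Finally fix $\omega$ with $C\omega\leqslant\frac12$. Then $(C\omega^2)^\ell\leqslant2^{-\ell}\omega^\ell\leqslant\frac14t^{-3}\omega^\ell$ for $t\geqslant T_0$.
\end{proof}

\begin{lem}\label{lemshort}
Given $T_0$, if $K$ is large, then $\|\p_t^nF(t)\|\leqslant\frac12\delta_1W_n(t)$ for $t\leqslant\min(T,T_0)$ and $n\leqslant N_1$.
\end{lem}
\begin{proof}
By \eqref{VPu}, $\p_tF=-P\int gH'du$. Lemma \ref{lemg} then gives $\|\p_t^nF\|\leqslant C\delta_1B_{n-1}$, which suffices for $n\geqslant n_0(T_0)$. For $1\leqslant n<n_0$, we have $\|\p_t^nF\|=\|(\p_t+c\p_x)^nE\|\leqslant C(T_0)\delta$ by the finite time theory.

For $n=0$, we have $\|F(t)\|\leqslant C(T_0)\delta+\|\varphi'\|$. If $T\leqslant T_0$, then $\|\varphi'\|\leqslant C\lambda\leqslant C(T_0)\delta$. If $T>T_0$, Lemma \ref{lemlow} at time $T_0$ gives $\|\varphi'\|\leqslant C(T_0)\delta+\frac14\delta_1W_0(T_0)$. Since $W_0$ is decreasing and $\delta=\delta_1/K$, the lemma follows.
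\end{proof}

\subsection{Derivatives of high order}
Let $\chi(t)$ be a Gevrey-$\sigma$ function equal to $0$ for $t\leqslant1$ and to $1$ for $t\geqslant2$, and put $\widetilde F=\chi F$. The travel time from $x'$ to $x>x'$ is $\tau\triangleq(\theta(x,u)-\theta(x',u))/u$. For $q$ vanishing when $t\leqslant1$ and supported in $u\in I$, and for an amplitude $\mathfrak a(x,x',u)$, set
$$\mathcal I_{\mathfrak a}[q](t,x)\triangleq\int_{x'<x}\int\mathfrak a\;q(t-\tau,x',u)\,du\,dx'.$$
We integrate $L(\chi g)=-\p_u(\widetilde Ff)/H'+p\chi'g$ along $L$ and insert the result in $\p_tF=-P\int gH'du$. An integration by parts shows that $\mathcal I_1[\p_uq]=\p_t\mathcal I_{\tau_u}[q]$. Hence, for $t\geqslant2$,
\begin{equation}\label{volt}
\p_t\big(F+\cB[f]\big)=\mathcal S,\qquad\cB[q]\triangleq-P\mathcal I_{\tau_u}[\widetilde Fq],\qquad\mathcal S\triangleq-P\mathcal I_{pH'}[\chi'g].
\end{equation}
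The next lemma transfers time derivatives under the integral with almost no loss.

\begin{lem}\label{kernel}
Let $\mathfrak a$ be holomorphic in $u\in\cD_3$. With $u=U(t,x,y)$ and $s=t-\tau$, we have
$$\p_t^n\mathcal I_{\mathfrak a}[q]=\sum_{m=0}^n\int_{x'<x}\int c_{n,m}\,(D^mq)(s,x',y)\,dy\,dx',\qquad|c_{n,m}|\leqslant\frac{C\sup_{\cD_3}|\mathfrak a|}t\,\frac{n!}{m!}\Big(\frac Ct\Big)^{n-m}\Big(\frac st\Big)^{(1-\frac\kappa4)m}.$$
The coefficient $c_{n,m}$ extends holomorphically in $y$ to the disc of radius $rs$, with the same bound.
\end{lem}
\begin{proof}
The points $(t,x,u)$ and $(s,x',u)$ have the same phase $y$. Therefore
$$\mathcal I_{\mathfrak a}[q]=\iint\widetilde{\mathfrak a}\,q\big(S(t,y),x',y\big)dy\,dx',\qquad\widetilde{\mathfrak a}=\frac{\mathfrak a}{t-\vartheta_u},\qquad S=t\varrho(U,y),\qquad\varrho(u,y)\triangleq1-\frac{\theta(x,u)-\theta(x',u)}{\theta(x,u)-y}\cdot$$
By Taylor's formula, the identity holds with
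$$c_{n,m}=\frac1{m!}\p_\zeta^n\Big[\widetilde{\mathfrak a}(t+\zeta,y)\big(S(t+\zeta,y)-S(t,y)\big)^m\Big]_{\zeta=0}.$$
Only the points with $s\geqslant1$ matter. At such a point $\varrho=s/t$. On the polydisc of radii $(rt,rs)$ around $(t,y)$, the modulus of $\theta(x,U)-y$ is comparable to $t$. Moreover $x-x'$ is comparable to $t-s$, and $|\vartheta_u(x,u)-\vartheta_u(x',u)|\leqslant C\varepsilon\min(1,t-s)$. Thus
$$|\p_u\varrho|\leqslant C\varepsilon\frac{\min(1,t-s)}t,\qquad|\p_y\varrho|\leqslant C\frac{t-s}{t^2}\cdot$$
Since $\p_tS=\varrho+t\,DU\,\p_u\varrho$, on this polydisc we have
$$|\p_tS|\leqslant\frac st\Big(1+C\varepsilon\frac{\min(1,t-s)}s+Cr\frac{t-s}t\Big)\leqslant\frac st\Big(1+C(\varepsilon+r)\log\frac ts\Big)\leqslant\Big(\frac st\Big)^{1-\frac\kappa4},$$
for $r$ and $\varepsilon$ small. We conclude by Cauchy's inequality on $|\zeta|=rt$.
\end{proof}

Let $t\geqslant T_0/2$ and $n\geqslant\ell(t)$. As $\chi'$ is supported in $[1,2]$, Lemmas \ref{lemg} and \ref{kernel} give
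\begin{equation}\label{source}
\|\p_t^{n-1}\mathcal S(t)\|\leqslant C\delta_1M_n\big(Ct^{\frac\kappa4-1}\big)^{n-1}\leqslant t^{-1}\delta_1W_n(t).
\end{equation}
Next, suppose that
\begin{equation}\label{qbound}
\|D^jq(s)\|\leqslant CB_j(s)(t/s)^{\kappa j/2},\qquad1\leqslant s\leqslant t,\quad j\leqslant n .
\end{equation}
This holds for $q=f$, by Lemmas \ref{lemg} and \ref{comp}. We expand
\begin{equation}\label{expand}
\p_t^n\cB[q]=-P\sum_{j\leqslant m\leqslant n}\binom mj\iint c_{n,m}\,(\p_t^{m-j}\widetilde F)(s,x')\,(D^jq)(s,x',y)\,dy\,dx'.
\end{equation}
We have $|\tau_u|\leqslant C(t-s)$, $dy\,dx'\leqslant Ct\,du\,ds$ and $\|\p_t^i\widetilde F(s)\|\leqslant C\delta_1s^{-3}B_i(s)$. By Lemma \ref{comb}, the term $(m,j)$ is bounded by
\begin{equation}\label{master}
C\delta_1W_n(t)\,(Ct^{-\kappa})^{n-m}\binom mj^{1-\sigma}\int_1^t(t-s)\Big(\frac st\Big)^{\frac{\kappa m}4-3}ds .
\end{equation}
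The integral is always at most $t^5$. If $m\geqslant n/2$, then
\begin{equation}\label{memory}
(s/t)^{\frac{\kappa m}4-3}\leqslant\exp\Big(-\frac{\kappa n(t-s)}{16t}\Big),
\end{equation}
and the integral is at most $C(t/n)^2$. Summing over $(m,j)$ and using \eqref{volt} and \eqref{source}, we find
$$\|\p_t^nF(t)\|\leqslant C\big((t/n)^2+t^{-1}\big)\delta_1W_n(t).$$
We fix $\Lambda$ large, and obtain the conclusion of Proposition \ref{boot} for $t\geqslant T_0$ and $n\geqslant\Lambda t$.

\subsection{Derivatives of intermediate order}\label{mid}
Fix $t_*\in[T_0,T]$ and $\ell(t_*)\leqslant n\leqslant\Lambda t_*$, and let $t\in[t_*/2,t_*]$. In this range, the memory \eqref{memory} is too short for echoes to form, and the problem reduces to a linear one.

Fix a compactly supported Gevrey-$\sigma$ mollifier whose moments of orders $1,\dots,\lceil6/\kappa\rceil$ vanish; a combination of dilates of a bump function will do. Let $\widetilde\mu$ be the mollification of $\mu_*$ at scale $t_*^{-\kappa/2}$. By \eqref{small} and Lemma \ref{scat}, for fixed $k$ and for all $j$,
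\begin{equation}\label{moll}
\|\widetilde\mu\|_{C^k}\leqslant C_k,\qquad\|\widetilde\mu-\mu_*\|_{C^k}\leqslant C_kt^{-3},\qquad\|\widetilde\mu^{(j)}\|\leqslant C(Ct^{\kappa/2})^jj!^\sigma .
\end{equation}
By Lemma \ref{comp}, $\widetilde\mu(u)$ satisfies \eqref{qbound}.

\step{Absence of echoes} We claim that, for $J$ large,
\begin{equation}\label{noecho}
\|\p_t^n\cB[f-\widetilde\mu](t)\|\leqslant C_*t^{-1}\delta_1W_n(t).
\end{equation}
We use \eqref{expand} and \eqref{master} with $q=f-\widetilde\mu$, and measure all terms in units of $\delta_1W_n(t)$. The terms with $n-m>J$ contribute $C_*t^{5-\kappa J}$. In the others the integral in \eqref{master} is at most $Ct^2$, so it suffices to gain a factor $C_*t^{-3}$.

The region $x-x'>at/8$ gains $e^{-n/C}$ by \eqref{memory}, which is enough as $n\geqslant\ell(t)$. In the remaining region $s\geqslant t/2$ and $\widetilde F=F$. The terms with $j>J$ and $m-j>J$ gain in total
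$$m\binom mJ^{1-\sigma}\leqslant C_*\ell(t)^{1-(\sigma-1)J}\leqslant C_*t^{-3}.$$
If $m-j\leqslant J$, the gain comes from $W_{m-j}(s)=s^{-3}\omega^{\ell(s)}\leqslant C_*t^{-3}s^{-3}B_{m-j}(s)$.

There remain the terms with $j\leqslant J$. For them we write
$$q=(\Gamma-\Gamma_T)+(\mu_*-\widetilde\mu)+\sum_{l\neq0}\widehat{\Gamma_T}(l,u)e^{ily}.$$
By Lemma \ref{scat} and \eqref{moll}, applying $D^j$ to the first two pieces gives at most $C_*t^{-3}B_j(s)$. In the last piece, $D$ does not act on $e^{ily}$, and we integrate by parts $k\geqslant2$ times in $y$. There is no boundary term, since $\Gamma_T$ has compact support in $u$.

Each derivative falling on $c_{n,m}$ or on $D^j\widehat{\Gamma_T}(l,U)$ gains $C_k/t$. For the remaining factor we use $|\p_y^iS|\leqslant C_i(t-s)t^{-i}$ for $i\geqslant1$, and $B_{i+1}(s)\leqslant C_kn^\sigma t^{-\beta}B_i(s)$ for $i\leqslant n+k$. They give
$$\big|\p_y^i\big[(\p_t^{m-j}F)(S,x')\big]\big|\leqslant C_k\delta_1s^{-3}B_{m-j}(s)\Big(\frac{1+n^\sigma t^{-\beta}(t-s)}t\Big)^i,\qquad i\leqslant k .$$
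By \eqref{memory}, each power of $t-s$ costs $C_kt/n$. The total gain is thus
$$C_k|l|^{-k}\big(t^{-1}+n^{\sigma-1}t^{-\beta}\big)^k\leqslant C_k|l|^{-k}t^{(\sigma-1-\beta)k}.$$
Since $\sigma<1+\beta$, a large fixed $k$ proves \eqref{noecho}.

\step{The convolution kernel} Taking $\tau$ instead of $u$ as variable, we have $\cB[\widetilde\mu]=G*\widetilde F$. The convolution is in time over $[0,t]$, and
$$G(\tau)F(x)\triangleq P\int_{x'<x}\widetilde\mu(u)F(x')dx',\qquad\text{where }u\tau=\theta(x,u)-\theta(x',u).$$
This $u$ is holomorphic in $\tau$ on discs of radius $r\tau$. Let $G_j\triangleq\tau^{j-1}\p_\tau^j(\tau G)$. By Lemma \ref{comp} and \eqref{moll},
\begin{equation}\label{Gcrude}
\|G_j(\tau)\|\leqslant C\tau M_jt^{\kappa j/2}\quad\text{for all }j,\qquad\|G_j(\tau)\|\leqslant C_*\tau\quad\text{for }j\leqslant J .
\end{equation}
For $\tau\geqslant1$, set $\Theta(u)=u\tau-\theta(x,u)+\theta(x',u)$. By Poisson summation, the kernel of the integral on $\T\times\T$ is
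$$\sum_{\Theta(u)\in2\pi\mathbb Z}\widetilde\mu(u)=\frac1{2\pi}\int\widetilde\mu\,\Theta'du+\sum_{l\neq0}\frac i{2\pi l}\int\widetilde\mu'e^{il\Theta}du .$$
The first term is a function of $x$ plus a function of $x'$. It does not contribute, because of $P$ and because $F$ has zero mean. In the others $\Theta'=\tau+O(\varepsilon)$, and the higher derivatives of $\Theta$ are bounded. Non-stationary phase gives $\|G_j(\tau)\|\leqslant C_*\tau^{-3}$ for $j\leqslant J$.

Let $G^0$ be the kernel corresponding to $\varphi=0$ and $\widetilde\mu=\mu$. From the definition, $\|(G-G^0)(\tau)\|\leqslant C_*\tau(\delta_1+t^{-3})$. Combining these bounds,
\begin{equation}\label{GL1}
\|G_j\|_{L^1}\leqslant C_*\quad(j\leqslant J),\qquad\|G-G^0\|_{L^1}\leqslant C_*(\delta_1+t^{-3})^{1/2}.
\end{equation}

\step{Inversion} Let $Y_i\triangleq t^i\p_t^i\widetilde F$, so that $\|Y_i(s)\|\leqslant C\delta_1M_is^{\kappa i-3}$. Put
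$$\Upsilon\triangleq\delta_1M_nt_*^{\kappa n-3}=t_*^n\delta_1W_n(t_*).$$
Differentiating $G*\widetilde F=\int_0^1tG(t(1-\varsigma))\widetilde F(t\varsigma)d\varsigma$, we get
$$t^n\p_t^n(G*\widetilde F)=\sum_{j=0}^n\binom njG_j*Y_{n-j}.$$
By \eqref{GL1} and Lemma \ref{comb}, the terms $1\leqslant j\leqslant J$ are bounded by $C_*t^{-\kappa}\Upsilon$. By \eqref{Gcrude}, those with $j>J$ sum to at most $Ct^{5-\kappa J/2}\Upsilon$. Together with \eqref{volt}, \eqref{source} and \eqref{noecho}, this gives on $[t_*/2,t_*]$
$$\|Y_n+G^0*Y_n\|\leqslant C_*\big(T_0^{-\kappa}+\delta_1^{1/2}\big)\Upsilon .$$
The same bound holds on $[0,t_*/2]$, where $\|Y_n\|\leqslant C2^{-\kappa n}\Upsilon$. Furthermore, since $n\geqslant\ell(t_*)$, for all $t\leqslant t_*$ we have
$$\Big\|\int_0^tY_n\Big\|=\Big\|tY_{n-1}-n\int_0^tY_{n-1}\Big\|\leqslant C\frac{t_*^\beta}{Rn^\sigma}\Upsilon\leqslant\frac C\omega\Upsilon .$$
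Lemma \ref{PW} now yields
$$\|Y_n(t_*)\|\leqslant\Big(C(\omega_0)C_*\big(T_0^{-\kappa}+\delta_1^{1/2}\big)+\frac{C\omega_0}\omega\Big)\Upsilon\leqslant\frac12\Upsilon,$$
provided we choose $\omega_0$ small, then $T_0$ large, then $\delta_1$ small. This was the last remaining case, and Proposition \ref{boot} is proved.

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $T_1$ and $N_1$ as in Proposition \ref{boot}. Consider the set of $T\in[1,T_1]$ for which $f(T)\in\mathcal U$ and \eqref{BA} holds. It contains $T=1$ for $K$ large, by Lemma \ref{jets}. The attached wave depends continuously on $T$, and \eqref{BA} involves finitely many derivatives. By \eqref{small}, the bound on the support and Proposition \ref{boot}, this set is closed and open. Since $T_1$ and $N_1$ are arbitrarily large, \eqref{BA} and Lemma \ref{scat} hold for all $T$, $n$ and $k$.

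Along a sequence $T\to\infty$, the speeds converge, the potentials converge by Montel's theorem, and $\Gamma_T$ converges in every $C^k$ to some $\Gamma_\infty$. The attached waves thus converge to a smooth electron-state $(f_\infty,\varphi,c)$, whose profile is the mean of $\Gamma_\infty$ in $y$. We pass to the limit in \eqref{BA} and Lemma \ref{scat} at fixed $t$. Since $\omega^{\ell(t)/3}\leqslant C_*e^{-t^\eta}$, we obtain (i) and the scattering estimate in (ii). In the moving frame $f=\Gamma_\infty(\theta-ut,u)+o(1)$, so weak convergence follows from the Riemann-Lebesgue lemma.

For (iii), we return to the initial time $0$. At fixed $t$, $\delta^{-1}\widehat\Phi(t,1)$ converges as $\delta\to0$ to the solution of the linearized equation
$$Y+G_1^0*Y=Z,\qquad Z(t)=\int\widehat h(1,v)e^{-ivt}dv,$$
in the notation of Lemma \ref{PW}. By the proof of that lemma, $Y=Z'+\omega_0\int_0^tZ'$ with $Z'=Z+r_1*Z$. Hence, as $t\to\infty$,
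$$Y(t)\to\frac1{\Delta_1'(0)}\int_0^\infty Z=\frac1{\cP'(0)}\int\frac{\widehat h(1,v)}vdv .$$
We conclude from (i), letting first $\delta\to0$ and then $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\varphi_\lambda=\varphi(\lambda,\mu)$, $c_\lambda=c(\lambda,\mu)$ and
$$f_\lambda(x,v)=\langle\mu\rangle=\frac1{2\pi}\int_\T\mu\big(c_\lambda+V(x',u)\big)\frac u{V(x',u)}dx',\qquad u=u(x,v).$$
Here $c_\lambda+V(x',u)=v+O(\lambda)$ and $u/V=1+O(\lambda)$, holomorphically in $(x,v)$. By Lemma \ref{comp}, $\|f_\lambda-\mu\|_{\sigma,R_0}\leqslant C\lambda$ for $R_0$ large. The support lies in $\T\times(a,b)$, so Theorem \ref{thm1} applies to $f_{\rm in}$ when $\lambda$ and $d$ are small.

Let $t_1$ be large and $\epsilon_1=e^{-t_1^\eta}$. For $d$ small, $f$ and $E$ stay within $\epsilon_1$ of the unperturbed wave on $[0,t_1+1]$. By Theorem \ref{thm1}-(i),
$$\|\varphi'(\cdot-ct)-\varphi_\lambda'(\cdot-c_\lambda t)\|\leqslant C\epsilon_1,\qquad t_1\leqslant t\leqslant t_1+1 .$$
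Looking at the first harmonic, we get $|c-c_\lambda|\leqslant C\epsilon_1/\lambda$. It follows that
$$\|\varphi-\varphi_\lambda\|_{C^1}+\sup_{t\leqslant t_1}\|f(t,\cdot+ct,\cdot)-f_\lambda\|\leqslant C_\lambda t_1\epsilon_1 .$$
After time $t_1$, along characteristics, $f$ is constant and the energy $\frac12(v-c)^2+\varphi$ varies by at most $C\int_{t_1}^\infty e^{-t^\eta}dt\leqslant Ct_1\epsilon_1$. Up to an error $C_\lambda t_1\epsilon_1$, the function $f_\lambda$ is a Lipschitz function of this energy on $\T\times I$. So the last bound extends to all $t\geqslant0$. It remains to take $t_1$ large, which also ensures $\varphi\neq0$.
\end{proof}

\appendix
\section{Elements of Gevrey calculus}
We collect three standard facts.

\begin{lem}\label{comb}
We have
$$\binom njM_jM_{n-j}\leqslant\binom nj^{1-\sigma}M_n,\qquad\sum_{j=1}^{n-1}\binom nj^{1-\sigma}\leqslant Cn^{1-\sigma},\qquad\sum_{j=1}^n\binom njM_jM_{n+1-j}\leqslant CRnM_n .$$
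\end{lem}
\begin{proof}
The first inequality follows from $\binom njj^j(n-j)^{n-j}\leqslant n^n$. The second follows from $\binom nj\geqslant2^{j-1}n/j$ for $1\leqslant j\leqslant n/2$. The third follows from the first two at rank $n+1$, since $M_{n+1}\leqslant CRn^\sigma M_n$.
\end{proof}

\begin{lem}\label{comp}
Let $\psi$ be holomorphic on a polydisc of radius $\rho$ around a real point $z_0$, real at real points, with $|\psi-\psi(z_0)|\leqslant C$. Assume $|\p^\alpha q(\psi(z_0))|\leqslant R_1^{|\alpha|}|\alpha|!^\sigma$ for all $\alpha$, where $R_1\geqslant1$. Then
$$|\p^\alpha(q\circ\psi)(z_0)|\leqslant2(C'R_1/\rho)^{|\alpha|}|\alpha|!^\sigma .$$
\end{lem}
\begin{proof}
Replace $q$ by its Taylor polynomial of degree $N=|\alpha|$. By Schwarz's lemma, on the polydisc of radius $\rho/(C'R_1)$ the composition is bounded by $\sum_{j\leqslant N}2^{-j}j!^{\sigma-1}\leqslant2N!^{\sigma-1}$. Now apply Cauchy's inequality.
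\end{proof}

\begin{lem}\label{jets}
At the initial time, $\|\p^\alpha_{t,x,v}(f-\mu)\|+\|\p^\alpha_{t,x}E\|\leqslant\delta\,C^{|\alpha|+1}|\alpha|!^\sigma$.
\end{lem}
\begin{proof}
Increasing $R_0$, we may assume $\|\mu\|_{\sigma,R_0}<\infty$. The function $q=f-\mu$ solves $\p_tq=-v\p_xq-E\p_v(\mu+q)$. At the initial time all its derivatives are supported in $v\in[a,b]$, and each derivative of $E$ is controlled by the same derivative of $q$. We prove by induction on $n$ that
$$\|\p_t^n\p_{x,v}^\gamma q\|\leqslant\delta R_1^nR_0^{|\gamma|}(n+|\gamma|)!^\sigma .$$
With $N=n+|\gamma|$, Leibniz's rule and $\sum_j\binom Njj!^\sigma(N+1-j)!^\sigma\leqslant C(N+1)!^\sigma$ bound $\p_t^{n+1}\p^\gamma q$ by $CR_0\delta R_1^nR_0^{|\gamma|}(N+1)!^\sigma$. It suffices to take $R_1\geqslant CR_0$.
\end{proof}

\section{Two lemmas on the homogeneous equilibrium}
We use the half-line Paley-Wiener theorem \cite[Chap. 2, Thm. 4.1]{GLS}. It states that if the Laplace transform $\widetilde k$ of $k\in L^1(\mathbb R_+)$ satisfies $1+\widetilde k\neq0$ on $\operatorname{Re}z\geqslant0$, then $(1+\widetilde k)^{-1}=1+\widetilde r$ for some $r\in L^1(\mathbb R_+)$.

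\begin{lem}\label{PW}
Assume \eqref{S} and let $\omega_0>0$. For any $t_*$ and any continuous $Y$ on $[0,t_*]\times\T$ with zero mean in $x$,
$$\sup_t\|Y\|\leqslant C(\omega_0)\sup_t\|Y+G^0*Y\|+4\omega_0\sup_t\Big\|\int_0^tY\Big\| .$$
\end{lem}
\begin{proof}
On the mode $k$, $G^0$ acts as $G^0_k(\tau)=\tau\int\mu e^{-ikv\tau}dv$, whose $L^1$ norm is $Ck^{-2}$. For $k\geqslant1$ we have $1+\widetilde{G^0_k}=\Delta_k=1-k^{-2}\cP(iz/k)$; negative $k$ follow by conjugation. Let $Z=Y+G^0*Y$.

For $|k|\geqslant2$, \eqref{S} gives $Y_k=Z_k+r_k*Z_k$. A Neumann series shows that $\|r_k\|_{L^1}=O(k^{-2})$.

For $k=\pm1$, the function $\Delta_k/z$ is the transform of $-\int_\tau^\infty G_k^0\in L^1$. As the zero at the origin is simple, $(z+\omega_0)\Delta_k/z$ does not vanish on $\operatorname{Re}z\geqslant0$. Its inverse is $1+\widetilde{r_k}$ with $r_k\in L^1$, and
$$Y_k=Z_k+r_k*Z_k+\omega_0e^{-\omega_0\tau}*Y_k .$$
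After an integration by parts, the last term is at most $2\omega_0\sup_t|\int_0^tY_k|$. We conclude by summing $Y_k-Z_k$ over $k$.
\end{proof}

\begin{lem}\label{examples}
Let $\mu$ be Gevrey with support $[a',b']$, with $\mu'>0$ on $(a',v_*)$ and $\mu'<0$ on $(v_*,b')$. Assume $\cP(b')<1<\cP(a')<4$. Then a translate of $\mu$ satisfies \eqref{S} and is supported in $v>0$.
\end{lem}
\begin{proof}
For $\operatorname{Im}c>0$,
$$\operatorname{Im}\big[(c-v_*)\cP(c)\big]=\operatorname{Im}c\int\frac{(v-v_*)\mu'(v)}{|v-c|^2}dv<0,$$
which excludes $\cP(c)=k^2$. On $(a',b')$, $\operatorname{Im}\cP=\pi\mu'$ vanishes only at $v_*$, where $\cP<0$. Outside this interval $\cP(c)=\int\mu(v-c)^{-2}dv$. This is less than $1$ for $c\geqslant b'$, and increases from $0$ to $\cP(a')$ on $(-\infty,a']$. So the only root has $k=1$ and $c<a'$, and we translate it to $0$.
\end{proof}

For any such single bump with $\cP(a')>\cP(b')$, the three inequalities hold for an open interval of multiples of $\mu$. This applies to $\exp(-v-v^{-2}(1-v)^{-2})$ on $(0,1)$, which is strictly log-concave, of Gevrey class $3/2$, and satisfies $\mu(v)>\mu(1-v)$ for $0<v<\frac12$.

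\begin{thebibliography}{99}\small
\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, Ann. PDE 2 (2016).
\bibitem{BGK} I. B. Bernstein, J. M. Greene, M. D. Kruskal, \emph{Exact nonlinear plasma oscillations}, Phys. Rev. 108 (1957).
\bibitem{BGHP} D. Bian, E. Grenier, W. Huang, B. Pausader, \emph{Stability and instability of small BGK waves}, arXiv:2601.10030.
\bibitem{BP} V. S. Buslaev, G. S. Perelman, \emph{Scattering for the nonlinear Schr\"odinger equation: states close to a soliton}, St. Petersburg Math. J. 4 (1993).
\bibitem{CL} S. Chaturvedi, J. Luk, \emph{Linear and nonlinear phase mixing for the gravitational Vlasov-Poisson system under an external Kepler potential}, arXiv:2409.14626.
\bibitem{CR84} G.-H. Cottet, P.-A. Raviart, \emph{Particle methods for the one-dimensional Vlasov-Poisson equations}, SIAM J. Numer. Anal. 21 (1984).
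\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971).
\bibitem{De} B. Despr\'es, \emph{Scattering structure and Landau damping for linearized Vlasov equations with inhomogeneous Boltzmannian states}, Ann. Henri Poincar\'e 20 (2019).
\bibitem{FRS} E. Faou, F. Rousset, T. Seetohul, \emph{Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model}, arXiv:2609.16998.
\bibitem{FR26} L. Franzoi, E. Roulley, \emph{Quasi-periodic traveling electron layers}, arXiv:2605.25885.
\bibitem{GNR} E. Grenier, T. T. Nguyen, I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, Math. Res. Lett. 28 (2021).
\bibitem{GLS} G. Gripenberg, S.-O. Londen, O. Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge Univ. Press, 1990.
\bibitem{GL} Y. Guo, Z. Lin, \emph{The existence of stable BGK waves}, Comm. Math. Phys. 352 (2017).
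\bibitem{GS} Y. Guo, W. A. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995).
\bibitem{HM} M. Had\v zi\'c, M. Moreno, \emph{On absence of embedded eigenvalues and stability of BGK waves}, arXiv:2412.07025.
\bibitem{HD} J. P. Holloway, J. J. Dorning, \emph{Undamped plasma waves}, Phys. Rev. A 44 (1991).
\bibitem{Lin} Z. Lin, \emph{Nonlinear instability of periodic BGK waves for Vlasov-Poisson system}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{LZ} Z. Lin, C. Zeng, \emph{Small BGK waves and nonlinear Landau damping}, Comm. Math. Phys. 306 (2011).
\bibitem{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).
\bibitem{Ne} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).
\bibitem{R23} E. Roulley, \emph{Local and global bifurcation of electron-states}, arXiv preprint, September 2023.
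\bibitem{R26} E. Roulley, \emph{Ions-electrons-states for the two-component Vlasov-Poisson equation}, arXiv:2602.09293.
\bibitem{We} R. Weder, \emph{Asymptotic stability of Bernstein-Greene-Kruskal (BGK) waves, Landau damping, and scattering theory}, arXiv:2606.16194.
\end{thebibliography}
\end{document}
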